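\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cKO}{\mathcal{KO}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title[Stiefel-Whitney classes in families]
{Stiefel-Whitney classes of $\ell$-adic cohomology in families}
\author{Claude}
\date{Autonomous unpublished manuscript}
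\maketitle

\begin{abstract}
We prove T.~Saito's conjecture relating the second Stiefel-Whitney class of $\ell$-adic cohomology to the second Hasse-Witt class of de Rham cohomology, in its general form for proper smooth families. The base may be singular and of mixed characteristic, and the family need not be projective. The proof rests on an index theorem in \'etale real $K$-theory. For a base of finite type over a separably closed field, the same theorem shows that the two kinds of classes agree in all degrees.
\end{abstract}

Let $f\colon X\to S$ be a proper smooth morphism of even relative dimension $n$, with $2\ell$ invertible on $S$. By Poincar\'e duality, the $\ell$-adic cohomology and the de Rham cohomology of $f$ are self-dual, so each has characteristic classes in $H^*(S,\Z/2)$. For normal $S$, Saito \cite[Conjecture 7.2]{S} conjectured that
$$sw_2(H^\bullet_\ell(X/S))=hw_2(H^\bullet_{dR}(X/S))
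+\{2,hw_1(H^\bullet_{dR}(X/S))\}+\eta\cdot(c_\ell-c_2).$$
Here $\eta$ is a combination of Hodge numbers, and $c_\ell$ and $c_2$ come from the cyclotomic characters.

The main theorem of \cite{S} establishes five cases in which $S$ is the spectrum of a field. Two are over $p$-adic fields, under hypotheses on $p$ and on the reduction. The others are projective varieties over ${\mathbb R}$, fields containing $\bar\Q$, and hypersurfaces with $\ell>n+1$. The last two cases are proved there for families as well. In relative dimension $0$ the formula is due to Serre \cite{Se} for fields and to Esnault, Kahn and Viehweg \cite{EKV} for schemes. Its analogue in degree $1$, for projective varieties over a field, is proved in \cite{S1}; see also \cite{PP}. Related comparisons for orthogonal motives over number fields are given in \cite{CNM}.

We prove the conjecture in full, without the normality assumption (Theorem \ref{main}.1). The statement for families is finer than the one for fields, since $H^2(S,\Z/2)$ contains ${\rm Pic}(S)/2$, which vanishes at every point. If $S$ is of finite type over a separably closed field, we also prove that the total classes $sw$ and $hw$ are equal (Theorem \ref{main}.2).

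Both results come from an index theorem (Theorem \ref{index}). It says that the class of either cohomology in real $K$-theory is the integral of a universal characteristic class of the relative tangent bundle. It holds in every characteristic, mixed or not. Over a general base, however, we extract a closed formula only in degrees at most $2$.

The model for Theorem \ref{index} is the index theorem of Dwyer, Weiss and Williams for bundles of manifolds \cite{DWW}, with its self-dual version \cite{WW}. As there, the point is to lift the class of the constant sheaf along an assembly map. Our main step, Proposition \ref{assembly}, is that the \'etale assembly map becomes an equivalence after $K(1)$-localization. Studying the $K$-theory of locally acyclic families up to $\A^1$-homotopy is an idea of Abe \cite{Ab}, who used it for characteristic cycles. Lemma \ref{covers} is an elementary instance of the contractibility of spaces of rational maps, as in \cite{Ga}. The de Rham half of the index theorem is an \'etale form of the Gauss-Bonnet formula of Levine and Raksit \cite{LR}.

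In Section \ref{scls} we express the characteristic classes through $K$-theory. The theorems are stated in Section \ref{sthm}, where we also check the formula for towers of projective bundles. We study the assembly map in Section \ref{sula} and construct the universal classes in Section \ref{sloc}. In Section \ref{stop} we compare them over $\CC$. In Section \ref{sdesc} we descend this comparison to $\Z[\frac1{2\ell}]$.

\section{Characteristic classes and $K$-theory}\label{scls}

We fix a prime number $\ell$, possibly $2$, and put $B=\Spec\Z[\frac1{2\ell}]$. We write $H^i(S)=H^i(S,\Z/2)$ for \'etale cohomology. A unit $a$ has a class $\{a\}\in H^1(S)$, and $\{\ ,\ \}$ denotes the cup-product.

We use the following definitions from \cite[\S\S1, 6, 7]{S}. A smooth $\Q_\ell$-sheaf is one given by continuous representations of the fundamental groups of the connected components. If $V$ is an orthogonal smooth sheaf, $sw_1(V)$ is its determinant. The class $sw_2(V)$ is that of the pull-back of the Clifford double covering of the orthogonal group, normalized to split in rank $1$. For any smooth sheaf $W$, the class $\bar c_1(W)=sw_2(W\oplus W^\vee)$ is the obstruction to a square root of $\det W$ over $\bar\Q_\ell$ \cite[Corollary 1.2]{S}. We put $c_\ell=\bar c_1(\Q_\ell(1))$. In $H^2(\Z[\frac12])$ one has $c_2=\{-1,-1\}$ and $\{2,2\}=0$.

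The total Hasse-Witt class $hw$ of symmetric bundles is multiplicative. It equals $1+x$ on a symmetric line bundle of class $x\in H^1(S)$. For a symmetric strict perfect complex $C$, surgery on $C^{>0}$ gives a symmetric bundle $C^\natural$, and by \cite[Proposition 6.9, Definition 6.11]{S}
\begin{equation}\label{eqhw}
hw(C)=hw(C^\natural)\cdot\prod_{i>0}hw(C^i\oplus (C^i)^\vee)^{(-1)^i}.
\end{equation}

Next we turn to sheaves of spectra. In the rest of this section, schemes are of finite type over $B$ or over a separably closed field of characteristic $\neq2,\ell$. Let $\cD(S)$ be the $\infty$-category of $2$-complete hypersheaves of spectra on the small \'etale site of $S$, with unit object $\Sph$. A spectrum is regarded as a constant object of $\cD(S)$, and is thereby $2$-completed. For $E\in\cD(S)$ and $T\to S$, let $\Gamma(T,E)$ be the spectrum of sections of the pull-back, and put $E^0(T)=\pi_0\Gamma(T,E)$.

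By Bachmann's rigidity theorem \cite{Ba}, $\cD(S)$ is equivalent to the $2$-completed \'etale motivic stable category. It therefore has the six operations of \cite[\S2.4]{CD}. We need the following part of this formalism.

For a smooth morphism $p\colon U\to T$, the functor $p^*$ has a left adjoint $p_\sharp$ satisfying base change and the projection formula. By a {\it pointed smooth scheme} $(U/T,\sigma)$ we mean a separated smooth morphism $p$ with a section $\sigma$. The object $\Sph^\sigma=p_\sharp\sigma_*\Sph$ is invertible, and it is the cofiber of $(p|_{U-\sigma})_\sharp\Sph\to p_\sharp\Sph$. For a vector bundle $N$ with its zero section we write $\Sph^N$. If $N$ is the normal bundle of $\sigma$, homotopy purity gives an equivalence $\Sph^\sigma\simeq\Sph^N$. It commutes with base change and is the identity if $U=N$.

Let $f\colon X\to S$ be proper and smooth, with relative tangent bundle $T_f$. Let $p_1,p_2\colon X\times_SX\to X$ be the projections and $\Delta$ the diagonal. We regard $\Delta$ as a section of $p_2$, so that $\Sph^\Delta\simeq\Sph^{T_f}$. The exchange map
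\begin{equation}\label{eqpur}
{\mathfrak p}\colon f_\sharp=f_\sharp p_{1*}\Delta_*\longrightarrow
f_*p_{2\sharp}\Delta_*=f_*(\Sph^\Delta\otimes-)
\end{equation}
is an equivalence, and $f_\sharp\Sph$ is dualizable with dual $f_\sharp\Sph^{-T_f}$. The map ${\mathfrak p}$ is adjoint to the collapse map $f^*f_\sharp=p_{2\sharp}p_1^*\to p_{2\sharp}\Delta_*$. For $E\in\cD(S)$, the inverse of ${\mathfrak p}$ and the counit define
$$\int_f\colon\Gamma(X,\Sph^{T_f}\otimes f^*E)\simeq
\Gamma(S,f_\sharp f^*E)\longrightarrow\Gamma(S,E).$$
For $E=H\Z_2$ this is the usual trace map.

We call $E\in\cD(S)$ {\it lisse} if the homotopy sheaves of $E/2$ are finite and locally constant. Our schemes have bounded $2$-cohomological dimension \'etale locally, so Postnikov towers converge modulo $2$. Hence, as for complexes \cite[\S\S5, 6]{BS}, lisse objects embed fully faithfully in pro-\'etale hypersheaves. There they are the objects whose homotopy sheaves are smooth $\Z_2$-sheaves of finite type. Homotopy sheaves and truncations of lisse objects are taken in this sense. They commute with pull-back.

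\begin{lm}\label{lisse}
{\rm 1.} If $\Phi/2$ is bounded below and $\Phi\otimes H\F_2$ is lisse, then $\Phi$ is lisse. If $\Phi$ is $\Sph^\sigma$ or $f_\sharp\Sph$ as above and $E$ is lisse, then $\Phi\otimes E$ is lisse.

{\rm 2.} If $E$ is lisse, the presheaf $\underline E\colon T\mapsto\Gamma(T,E)$ on $S$-schemes of finite type is an $\A^1$-invariant hypersheaf for the $h$-topology.

{\rm 3.} Let $(E_k)$ be a tower of lisse objects. Assume that, at each geometric point, the limit of the stalks has finite homotopy groups modulo $2$. Then $\lim E_k$ is lisse and its formation commutes with pull-back. The same holds for homotopy fixed points of an action of the group $C_2$ of order $2$ on a lisse object.
\end{lm}

\begin{proof}
1. We have $\Phi\otimes H\F_2=\Phi/2\otimes H\Z$. So the first assertion follows from the Hurewicz theorem, by induction on the connective covers of $\Phi/2$. In the second assertion, $\Phi$ and its dual are bounded below modulo $2$. Hence $\Phi\otimes-$ has finite amplitude modulo $2$, and we may assume that $E$ is a locally constant sheaf of $\F_2$-vector spaces. Now $\Phi\otimes H\F_2$ is a shift of $\F_2$ or the dual of $Rf_*\F_2$, and both are lisse.

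2. Since $\underline E=\lim_j\underline{\tau_{\le j}(E/2^j)}$, this reduces to homotopy invariance and cohomological descent for torsion \'etale sheaves.

3. For each $i$, the $\pi_i(E_k/2)$ form a tower of finite locally constant sheaves with finite limit. Such a tower is pro-constant. Hence so is $(\tau_{[a,b]}(E_k/2))_k$ for all $a\le b$. By the local bound on cohomological dimension, a given homotopy sheaf of the limit depends only on one such truncation. The same applies after pull-back. For homotopy fixed points, use the tower given by the skeleta of $BC_2$.
\end{proof}

A duality ${\mathcal Hom}(-,\cL)$ on a stable $\infty$-category induces an action of $C_2$ on its connective $K$-theory. An object $C$ with a non-degenerate symmetric form, or {\it self-dual} object, has a class $[C]$ in $K^{hC_2}$. If $C'$ is obtained from $C$ by surgery on an isotropic map $N\to C$, then
\begin{equation}\label{eqsurg}
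[C]=[C']+[N\oplus N^\vee],
\end{equation}
and the last term is an additive function of the class of $N$ in $K_0$; see \cite{C9}. If $2$ is invertible, or if the space of pairings on $C$ is discrete, it suffices to give the symmetric form in the homotopy category.

Let $L_{K(1)}$ be $K(1)$-localization at the prime $2$. Let $KU$ and $KO$ denote the $2$-completed topological $K$-theory spectra. By Suslin \cite{Su}, $L_{K(1)}K(\CC)=KU$. The duality acts on it by complex conjugation, and $KU^{hC_2}=KO$. An element of $KO^0(S)$ has a rank and a total Stiefel-Whitney class $w=1+w_1+w_2+\cdots$, pulled back from $\Omega^\infty KO=\Z_2\times BO^\wedge_2$. The class $w$ takes sums to products.

We put $P=\tau_{\le2}\Sph$. The unit induces $P\simeq\tau_{[0,2]}KO$, and the rank, $w_1$ and $w_2$ identify $\Omega^\infty P$ with $\Z_2\times K(\Z/2,1)\times K(\Z/2,2)$. Thus an element of $P^0(S)$ is determined by its rank, $w_1$ and $w_2$.

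Let $\Lambda$ be $\Z/\ell^k$, $\Z_\ell$ or $\Q_\ell$. Let $D_{\rm lis}(S,\Lambda)$ be the $\infty$-category of dualizable pro-\'etale complexes of $\Lambda$-modules \cite{HRS}. We fix an embedding $\bar\Q_\ell\subset\CC$. It gives equivariant maps $K(\Z_\ell)\to K(\Q_\ell)\to KU$.

\begin{lm}\label{lmsw}
{\rm 1.} The map $K(\Lambda)\to K(D_{\rm lis}(-,\Lambda))$ is an equivalence modulo $2$ after pro-\'etale hypersheafification. Hence there is an equivariant map
$$K(D_{\rm lis}(S,\Lambda))\to\Gamma(S,K(\Lambda)),$$
natural in $S$ and $\Lambda$. In particular, a self-dual object $C$ of $D_{\rm lis}(S,\Z_\ell)$ or $D_{\rm lis}(S,\Q_\ell)$ has a class $[C]\in KO^0(S)$.

{\rm 2.} If $C\in D_{\rm lis}(S,\Q_\ell)$ is self-dual with smooth cohomology sheaves $V^q$, then
$$w_1[C]=sw_1(V^0),\qquad w_2[C]=sw_2(V^0)+\sum_{q<0}\bar c_1(V^q).$$
\end{lm}

\begin{proof}
1. For a $w$-contractible affine scheme $W$, the category $D_{\rm lis}(W,\Lambda)$ consists of the perfect complexes over the ring of continuous functions $\pi_0W\to\Lambda$ \cite[Lemma 1.2]{HRS}. We may check the assertion on stalks at the points of the profinite set $\pi_0W$. The ring of germs at a point is $\Lambda\oplus I$, where $I$ is the ideal of germs vanishing there.

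If $\Lambda$ is finite, then $I=0$. Otherwise $I$ is the same for $\Z_\ell$ and $\Q_\ell$. It is a $\Q$-vector space, and it is a henselian ideal by the implicit function theorem. For a henselian pair, relative $K$-theory agrees modulo $2$ with relative topological cyclic homology \cite[Theorem A]{CMM}. The latter vanishes modulo $2$ because $I$ is a $\Q$-vector space.

2. Apply (\ref{eqsurg}) to $\tau^{<0}C\to C$. This reduces us to a single orthogonal smooth sheaf $V$, of rank $r$, on a connected scheme. Its monodromy group $G$ is a compact $\ell$-adic Lie group. The construction in 1 applies equally on the site of profinite $G$-sets. So $w_i[V]$, like $sw_i(V)$, comes from the continuous cohomology of $G$.

Let $G^\delta$ be $G$ with the discrete topology. On $G^\delta$, both classes are the pull-back of the usual class $w_i$ along $BG^\delta\to BO_r(\CC)\simeq BO_r$. It remains to see that restriction to $G^\delta$ is injective on $H^1$ and $H^2$ with coefficients $\Z/2$. This is clear for $H^1$. A continuous extension of $G$ by $\Z/2$ is a compact $\ell$-adic Lie group, so its subgroups of finite index are open. Hence every abstract splitting is continuous, which gives the claim for $H^2$.
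\end{proof}

The presheaf $\cK\colon T\mapsto L_{K(1)}K(T)$ is an \'etale hypersheaf \cite{Th}, \cite[Theorem 1.3]{CM}. By the rigidity theorems of Gabber and Suslin, it is lisse and its formation commutes with pull-back. Let $C_2$ act on it by the duality ${\mathcal Hom}(-,\cO)$, and put $\cKO=\cK^{hC_2}$. By Lemma \ref{lisse}.3, $\cKO$ is lisse and is pulled back from $B$. Its stalk at $\Spec\CC\to B$ is $KO$.

A symmetric perfect complex $C$ on $S$ has a class $[C]\in\cKO^0(S)$. The form $\langle1\rangle$ defines a unit $\Sph\to\cKO$. It induces an equivalence $P\simeq\tau_{[0,2]}\cKO$, because it does so at one point of the connected scheme $B$. Through $\cKO^0(S)=(\tau_{\ge0}\cKO)^0(S)\to P^0(S)$ we obtain classes $w_1[C]$ and $w_2[C]$.

\begin{lm}\label{lmhw}
For a symmetric strict perfect complex $C$, we have
$$w_1[C]=hw_1(C),\qquad w_2[C]=hw_2(C)+\{2,hw_1(C)\}.$$
\end{lm}

\begin{proof}
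In the group $1+H^1(S)+H^2(S)$, let $\phi(C)$ be the quotient of $w[C]$ by $hw(C)(1+\{2,hw_1(C)\})$. It is multiplicative in $C$, and we must show that it is $1$. By (\ref{eqhw}) and (\ref{eqsurg}) we may assume that $C$ is a bundle. A symmetric bundle becomes an orthogonal sum of line bundles after a base change that is injective on $H^*$ \cite[\S\S1, 5]{EKV}. So it suffices to treat line bundles.

Let $L$ be a symmetric line bundle of class $x$. The double covering of class $x$ has trace form $C=\langle2\rangle\oplus(\langle2\rangle\otimes L)$. The class $[C]$ is the image under the unit of the class of the covering in $\Sph^0(S)$, defined by $B\Sigma_2\to\Omega^\infty\Sph$. Hence $w[C]$ is the class $1+x$ of the permutation representation. Since $hw(C)=1+x+\{2,x\}$, we get $\phi(\langle2\rangle)\phi(\langle2\rangle\otimes L)=1$. Replacing $L$ by $\langle2\rangle\otimes L$, we see that $\phi(L)$ is independent of $L$. So $\phi(L)=\phi(\langle1\rangle)=1$.
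\end{proof}

\section{Main theorem}\label{sthm}

From now on, $n=2m\ge0$ is an even integer. Let $S$ be a divisorial scheme over $B$, either separated or noetherian. This is the setting in which \cite[\S6]{S} defines $hw$ for symmetric perfect complexes, by choosing strict representatives. Let $f\colon X\to S$ be proper and smooth of relative dimension $n$. We consider the self-dual complexes
$$H^\bullet_\ell(X/S)=Rf_*\Q_\ell(m)[n],\qquad
H^\bullet_{dR}(X/S)=Rf_*\Omega^\bullet_{X/S}[n].$$
The de Rham trace is normalized to be $1$ on the class of a point. As in \cite[Corollary 6.17]{S}, the shift by $n$ gives the form $(-1)^m{\rm Tr}(x\cup y)$ on the middle de Rham cohomology.

With $V^q=R^{n+q}f_*\Q_\ell(m)$, the definitions in \cite[\S7]{S} are
$$sw_1(H^\bullet_\ell(X/S))=sw_1(V^0),\qquad
sw_2(H^\bullet_\ell(X/S))=sw_2(V^0)+\sum_{q<0}\bar c_1(V^q),$$
$$\eta=\eta(X)=\sum_{q<m}(-1)^q(m-q)\,{\rm rank}\,Rf_*\Omega^q_{X/S}.$$
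For $S$ as in Section \ref{scls}, Lemma \ref{lmsw} allows us to extend the first two definitions to all degrees by $sw(H^\bullet_\ell(X/S))=w[H^\bullet_\ell(X/S)]$.

\begin{thm}\label{main}
Let $f\colon X\to S$ be as above.

{\rm 1.} We have $sw_1(H^\bullet_\ell(X/S))=hw_1(H^\bullet_{dR}(X/S))$ in $H^1(S)$, and
$$sw_2(H^\bullet_\ell(X/S))=hw_2(H^\bullet_{dR}(X/S))
+\{2,hw_1(H^\bullet_{dR}(X/S))\}+\eta\cdot(c_\ell-c_2)$$
in $H^2(S)$. In particular, \cite[Conjecture 7.2]{S} is true.

{\rm 2.} If $S$ is of finite type over a separably closed field, then for every $i$
$$sw_i(H^\bullet_\ell(X/S))=hw_i(H^\bullet_{dR}(X/S)).$$
\end{thm}

When $S$ is the spectrum of a field, the formula in degree $2$ is equivalent to \cite[Conjecture 2.3]{S}, by \cite[Corollary 2.11]{S}. So the conclusion of \cite[Theorem 2.5]{S} holds for every proper smooth scheme of even dimension over every field of characteristic $\neq2,\ell$.

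We now state the index theorem. From here to the end of Section \ref{stop}, base schemes are of finite type over $B$, and need not be divisorial. Let ${\mathcal V}$ be the universal vector bundle on the stack $BGL_n$ over $B$. Let $r_q\colon GL_n^q\to B$ be the terms of the nerve of the smooth covering $B\to BGL_n$, and put
$$MT=\colim_{[q]\in\Delta^{\rm op}}r_{q\sharp}\Sph^{-{\mathcal V}}\in\cD(B).$$
By descent, maps $e\colon MT\to E$ are the same as sections of $\Sph^{\mathcal V}\otimes E$ on $BGL_n$. Such a map gives a class $e(N)\in(\Sph^N\otimes E)^0(T)$ for each vector bundle $N$ of rank $n$ on a scheme $T$.

By the Thom isomorphism, the mod $2$ homology sheaves of $MT$ are dual to spaces of polynomials in the Chern classes. So $MT$ is lisse by Lemma \ref{lisse}.1. By the comparison theorem, its stalk at $\CC$ is the $2$-completion of the Thom spectrum $MTU(n)=BU(n)^{-{\mathcal V}}$, a Madsen-Tillmann spectrum \cite{GMTW}.

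Let $u$ be the identity of $MT$. For $f\colon X\to S$ proper and smooth of relative dimension $n$, we put $[X]=\int_fu(T_f)\in MT^0(S)$. Since $\int_f$ is natural in the coefficients, every $e\colon MT\to E$ satisfies
\begin{equation}\label{eqPT}
e[X]=\int_fe(T_f).
\end{equation}

\begin{thm}\label{index}
There are maps $e_\ell\colon MT\to KO$ and $e_{dR}\colon MT\to\cKO$ in $\cD(B)$ with the following properties.

{\rm 1.} For every $S$ of finite type over $B$ and every proper smooth $f\colon X\to S$ of relative dimension $n$, we have
$$[H^\bullet_\ell(X/S)]=\int_fe_\ell(T_f),\qquad
[H^\bullet_{dR}(X/S)]=\int_fe_{dR}(T_f)$$
in $KO^0(S)$ and $\cKO^0(S)$ respectively.

{\rm 2.} The stalks of $e_\ell$ and $e_{dR}$ at $\CC$ are homotopic.
\end{thm}

The term $\eta\cdot(c_\ell-c_2)$ will come from the following case.

\begin{lm}\label{tower}
Let $X$ be a tower of projective bundles over $B$, of relative dimension $n$. Then, in degrees at most $2$,
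$$w[H^\bullet_\ell(X/B)]=1+\eta\cdot c_\ell,\qquad
w[H^\bullet_{dR}(X/B)]=1+\eta\cdot c_2.$$
\end{lm}

\begin{proof}
Let $b_j$ be the rank of the Chow group $CH^j$ of a geometric fiber. By the projective bundle formula, both cohomologies are obtained from $CH^*$ by extension of scalars, and $\eta=\sum_{j<m}(m-j)b_j$. We have $V^{2j-n}=\Q_\ell(m-j)^{b_j}$, so the first formula follows from Lemma \ref{lmsw}.2.

Give $CH^m$ the intersection form multiplied by $(-1)^m$. This lattice is unimodular. By the Hodge index theorem its signature is $\sum_j(-1)^{m-j}b_j$. So its negative index is $\nu=-\sum_{j<m}(-1)^{m-j}b_j$. After adding $\langle1\rangle\oplus\langle-1\rangle$ it becomes odd and indefinite, hence diagonal over $\Z$. Its Hasse-Witt class is therefore $(1+\{-1\})^\nu$.

By \cite[Corollary 6.17]{S}, we get $hw(H^\bullet_{dR}(X/B))=(1+\{-1\})^{N}$ with
$$N=\nu+\sum_{j<m}b_j=2\sum_{j<m,\ m-j\ {\rm odd}}b_j\equiv2\eta\bmod4.$$
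Hence $hw_1=0$ and $hw_2=\eta\cdot c_2$. We conclude by Lemma \ref{lmhw}.
\end{proof}

\section{Locally acyclic sheaves}\label{sula}

The aim of this section is to show that, up to homotopy and $K(1)$-locally, the $K$-theory of constructible sheaves comes from skyscraper sheaves. We start with coverings of the generic point of the affine line.

A polynomial is {\it primitive} if its coefficients generate the unit ideal. For a ring $A$, let $A(t)$ be the localization of $A[t]$ at the primitive polynomials. Let $\Delta^q=\Spec A_q$, with $A_q=\Z[u_0,\ldots,u_q]/(\sum u_i-1)$, be the algebraic simplex. The finite \'etale coverings of $\Spec A_q(t)$ form a groupoid with sum and product. Let $R_q$ be the ring spectrum obtained from it by group completion. Let $R=|R_\bullet|$ be the geometric realization.

\begin{lm}\label{covers}
We have $R\simeq H\Z$. In particular, $L_{K(1)}$ kills every $R$-module.
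\end{lm}

\begin{proof}
We first make two remarks on a ring $A$ and an ideal $J$.

A primitive polynomial over $A/J$ lifts to a primitive polynomial over $A$. Indeed, take any lift and add $jt^N$, with $N$ large and a suitable $j\in J$. Hence $(A/J)(t)=A(t)/JA(t)$.

A primitive polynomial $G(x_1,\ldots,x_r)$ over $A(t)$ takes a unit value on $A(t)^r$. Indeed, after clearing denominators, $G$ is a primitive polynomial in $t,x_1,\ldots,x_r$ over $A$. The substitution $x_i=t^{N^i}$, with $N$ large, keeps its monomials distinct.

Put $O=A(t)$ and $\bar O=O/JO$. We claim that every finite \'etale $\bar O$-algebra $C$ of degree $d$ lifts to $O$. Let $z_1,\ldots,z_r$ generate $C$ as a module. The discriminant of the characteristic polynomial of $\sum x_iz_i$ is a polynomial in the $x_i$ that is non-zero modulo every maximal ideal. So it takes a unit value, and $C=\bar O[y]/(\bar g)$ with $\bar g$ monic of unit discriminant.

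Let $g\in O[y]$ be a monic lift of $\bar g$. Choose $j\in JO$ such that $j$ and ${\rm disc}(g)$ generate the unit ideal. The discriminant of $g+j\sum_{i<d}x_iy^i$ is non-zero modulo every maximal ideal ${\mathfrak m}$ of $O$. Indeed, it is ${\rm disc}(g)$ if $j\in{\mathfrak m}$, and otherwise it is the generic discriminant after a change of variables. So it takes a unit value, which proves the claim.

Let $Y_q$ be the groupoid of coverings of degree $d$ of $\Spec A_q(t)$. Finite \'etale coverings satisfy descent for finite closed coverings. So, by the first remark, the $q$-th homotopy matching object of $Y_\bullet$ is the groupoid of coverings of degree $d$ of $\Spec(A_q/(u_0\cdots u_q))(t)$. By the claim, $Y_q$ maps onto it on $\pi_0$. Thus $Y_\bullet$ is a hypercovering of a point, and $|Y_\bullet|$ is contractible \cite[Lemma 6.5.3.11]{Lu}. Taking all $d$ together, the realization is the discrete monoid ${\mathbb N}$. Since group completion commutes with realization, $R\simeq H\Z$.
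\end{proof}

We consider presheaves of spectra on $S$-schemes of finite type. Let $L$ be the localization onto $\A^1$-invariant $h$-hypersheaves. It commutes with restriction along any $S'\to S$ of finite type.

Let $V$ be a valuation ring over $S$ with algebraically closed fraction field $F$. The {\it stalk} at $V$ of a presheaf $M$ is $\colim M(T)$, taken over the factorizations $\Spec V\to T\to S$ with $T$ of finite type. These stalks form a conservative family of points for the $h$-topology \cite{GK}. So $L$ inverts the maps that are equivalences on all stalks. It also inverts $M\to{\rm Sing}\,M=|M(-\times\Delta^\bullet)|$.

Put $\Lambda_k=\Z/\ell^k$. Let $X\to S$ be separated of finite type. Let $\cC_k(X/S)$ be the $\infty$-category of constructible complexes of $\Lambda_k$-modules of finite tor-dimension on $X$ that are universally locally acyclic over $S$. We put
$$M_k(X)\colon T\longmapsto K(\cC_k(X_T/T)).$$
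Hansen and Scholze \cite[Theorem 1.7, Proposition 1.8]{HS} prove two facts about these categories. The functor $T\mapsto\cC_k(X_T/T)$ takes cofiltered limits of affine schemes to colimits. For $V$ as above, restriction $\cC_k(X_V/V)\to\cC_k(X_F/F)$ is an equivalence. The latter category is the category $D_{ctf}(X_F,\Lambda_k)$ of all constructible complexes of finite tor-dimension. So the stalk of $M_k(X)$ at $V$ is $K(D_{ctf}(X_F,\Lambda_k))$.

Let $X^c(T)$ be the set of closed subschemes $i_Z\colon Z\to X_T$ such that $Z\to T$ is an open immersion. It is pointed by the empty subscheme. The stalk of $X^c$ at $V$ is $X(F)_+$. Indeed, a non-empty $Z\subset X_V$ of this kind is the reduced closure of its generic point. Conversely, $x\in X(F)$ extends to a $V$-point of a compactification of $X$, and we intersect this section with $X_V$. The same argument shows that $X_+\to X^c$ is bijective on stalks if $X$ is proper.

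For $Z\in X^c(T)$, the functor $N\mapsto i_{Z*}N$ takes perfect complexes of $\Lambda_k$-modules to $\cC_k(X_T/T)$. These functors define the {\it assembly map}
$$a\colon X^c\otimes K(\Lambda_k)\longrightarrow M_k(X),$$
where a pointed set stands for its suspension spectrum. We put
$$\hat A(X/S)=\lim_kL(X^c\otimes K(\Lambda_k))(S),\qquad
\hat M(X/S)=\lim_kLM_k(X)(S).$$

\begin{pr}\label{assembly}
The map $a\colon L_{K(1)}\hat A(X/S)\to L_{K(1)}\hat M(X/S)$ is an equivalence.
\end{pr}

\begin{proof}
Let $Y\subset X$ be closed, with open complement $U$. Direct image and restriction give sequences $Y^c\to X^c\to U^c$ and $M_k(Y)\to M_k(X)\to M_k(U)$, compatible with $a$. They are cofiber sequences on stalks. This is clear for the first. For the second it follows from the additivity theorem and the triangle $j_!j^*\to{\rm id}\to i_*i^*$ on $X_F$. By noetherian induction, we may therefore assume that there is an immersion $(t_1,\ldots,t_N)\colon X\to\A^N_S$.

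For an $S$-scheme $T$, consider the open subsets $W\subset\A^1_T$ that surject onto $T$. They are stable under finite intersection and base change. For $I\subset\{1,\ldots,N\}$, we put
$$M_k^I(T)=\colim_WK\Bigl(\cC_k\Bigl(\bigcap_{i\in I}t_i^{-1}(W)\Big/T\Bigr)\Bigr),$$
the intersection being taken in $X_T$. These presheaves form a cube under restriction, with $M_k^\emptyset=M_k(X)$. Let
$$M'_k={\rm fib}\Bigl(M_k(X)\to\lim_{I\neq\emptyset}M_k^I\Bigr)$$
be its total fiber.

We compute the stalk of $M'_k$ at $V$. The generic fibers of the quasi-compact open subsets $W\subset\A^1_V$ that surject onto $\Spec V$ are exactly the complements of the finite sets $\Sigma\subset F$. Indeed, $\prod_{s\in\Sigma}(t-s)$ has a scalar multiple that is primitive over $V$. For fixed $\Sigma$, apply the cofiber sequence above in each direction of the cube. The total fiber is $K(D_{ctf}(X_F\cap\Sigma^N,\Lambda_k))$. So the stalk of $M'_k$ is $\bigoplus_{x\in X(F)}K(\Lambda_k)$.

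Let $X'(T)\subset X^c(T)$ consist of those $Z$ for which some $W$ is disjoint from all the $t_i(Z)$. By the preceding paragraph, the presheaf $X'$ has the same stalks as $X^c$. For $Z\in X'(T)$, the functor $i_{Z*}$ becomes zero on $t_i^{-1}(W)$ for small $W$. So the restriction of $a$ lifts canonically to $X'\otimes K(\Lambda_k)\to M'_k$. This lift is an equivalence on stalks, and it is compatible with the change of $k$. Hence the cofiber of $\hat A(X/S)\to\hat M(X/S)$ is the finite limit
$$\lim_{I\neq\emptyset}\ \lim_kLM_k^I(S).$$

By Lemma \ref{covers}, it now suffices to make $\lim_kLM_k^I(S)$ an $R$-module for each $I\neq\emptyset$. Choose $i\in I$. A covering of $\Spec A_q(t)$ spreads out to a finite \'etale covering $\pi$ of an open subset of $\A^1_{\Delta^q}$ that surjects onto $\Delta^q$. Tensor product with the locally constant sheaf $t_i^*\pi_*\Lambda_k$ preserves universal local acyclicity. So it acts on the colimit of categories that defines $M_k^I(T\times\Delta^q)$. Sums and products of coverings go to direct sums and tensor products.

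Thus $M_k^I(T\times\Delta^q)$ is an $R_q$-module, naturally in $T$, $q$ and $k$. Therefore $({\rm Sing}\,M_k^I)_k$ is a tower of presheaves of $R$-modules. So is $(LM_k^I)_k=(L\,{\rm Sing}\,M_k^I)_k$, and the assertion follows.
\end{proof}

\section{Local classes}\label{sloc}

Here we prove Theorem \ref{index}.1. The pointed smooth schemes of relative dimension $n$ form a category, whose morphisms are the cartesian squares compatible with the sections. For a lisse $E\in\cD(B)$, a {\it local class} with values in $E$ is an element
$$\gamma\in\pi_0\lim_{(U/T,\sigma)}\Gamma(T,\Sph^\sigma\otimes E).$$
Its restriction to vector bundles with their zero sections is a section of $\Sph^{\mathcal V}\otimes E$ on $BGL_n$. So it gives a map $e\colon MT\to E$.

\begin{lm}\label{deform}
If $N$ is the normal bundle of $\sigma$, then $\gamma(U/T,\sigma)=e(N)$ under homotopy purity. In particular, $\gamma(X\times_SX/X,\Delta)=e(T_f)$ for $f\colon X\to S$ proper and smooth of relative dimension $n$.
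\end{lm}

\begin{proof}
The deformation to the normal cone is a pointed smooth scheme over $T\times\A^1$. Its fibers at $1$ and $0$ are $(U,\sigma)$ and $(N,0)$, and its section has normal bundle $N\times\A^1$. The value of $\gamma$ on it lies in $(\Sph^N\otimes E)^0(T\times\A^1)$. By Lemma \ref{lisse}, the restrictions of this value to $1$ and $0$ are equal.
\end{proof}

So it suffices to prove the next two propositions, and to let $e_\ell$ and $e_{dR}$ be the maps attached to $\gamma_\ell$ and $\gamma_{dR}$.

\begin{pr}\label{prl}
There is a local class $\gamma_\ell$ with values in $KO$ such that
$$[H^\bullet_\ell(X/S)]=\int_f\gamma_\ell(X\times_SX/X,\Delta)$$
for every proper smooth $f\colon X\to S$ of relative dimension $n$.
\end{pr}

\begin{proof}
Let $U\to T$ be separated and smooth of relative dimension $n$. The relative Verdier dual ${\mathcal Hom}(-,\Lambda_k(n)[2n])$ is a duality on $\cC_k(U/T)$, and it commutes with base change \cite{LZ}, \cite[\S3]{HS}. So $C_2$ acts on the tower $(M_k(U))_k$.

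For $Z\in U^c(T)$, the cycle class $i_{Z*}\Lambda_k\to\Lambda_k(n)[2n]$ makes $i_{Z*}\Lambda_k$ self-dual. Since $n$ is even, multiplication makes $\Lambda_k(m)[n]$ self-dual. The spaces of pairings on these objects are the discrete sets $H^0(Z,\Lambda_k)$ and $H^0(U,\Lambda_k)$. So both forms are coherently symmetric and compatible with changes of $T$ and $k$.

It follows that $a$ is equivariant, where $C_2$ acts on $K(\Lambda_k)$ by the linear dual and trivially on $U^c$. It also follows that the $\Lambda_k(m)[n]$ define a point of $\hat M(U/T)^{hC_2}$. An equivariant map that is an equivalence induces an equivalence on homotopy fixed points. So, by Proposition \ref{assembly}, this point determines a point
$$\xi(U/T)\in\bigl(L_{K(1)}\hat A(U/T)\bigr)^{hC_2}.$$
It is unique up to a contractible choice, and hence functorial for base change.

Next we map $\xi$ to \'etale cohomology. The map $K(\Z_\ell)\to\lim_kK(\Lambda_k)$ is an equivalence modulo $2$ \cite[Theorem 5.5]{CMM}. All these spectra have finite homotopy groups modulo $2$. So the same map is an equivalence in $\cD(T)$, by Lemma \ref{lisse}.3. Let $\Phi\in\cD(T)$ be one of the two dualizable objects in Lemma \ref{lisse}.1, and let $g\colon\Sigma^\infty U^c\to\underline\Phi$ be a map of presheaves. By Lemma \ref{lisse}.2, it induces an equivariant map
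$$\hat A(U/T)\to\lim_k\Gamma(T,\Phi\otimes K(\Lambda_k))
=\Gamma(T,\Phi\otimes K(\Z_\ell))\to\Gamma(T,\Phi\otimes KU).$$
The last spectrum is a $2$-complete $KU$-module, so it is $K(1)$-local. Its homotopy fixed points are $\Gamma(T,\Phi\otimes KO)$ by Lemma \ref{lisse}.3. We obtain a point $g_*\xi(U/T)$ of $\Gamma(T,\Phi\otimes KO)$.

Let $\sigma$ be a section of $U\to T$. Let $U^c_\sigma\subset U^c$ consist of those $Z$ that are disjoint from $\sigma$. Over a local base, if $Z$ meets $\sigma$, it does so over the closed point, and then $Z$ is a section. Hence $U_+/(U-\sigma)_+\to U^c/U^c_\sigma$ is bijective on stalks. The canonical map from the source to $\underline{\Sph^\sigma}$ therefore extends uniquely to the target. This gives the collapse map $g_\sigma\colon\Sigma^\infty U^c\to\underline{\Sph^\sigma}$, functorial for base change. We define
$$\gamma_\ell(U/T,\sigma)=g_{\sigma*}\xi(U/T).$$

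Now let $f\colon X\to S$ be proper and smooth. We may replace $X^c$ by $X_+$. Let $g\colon\Sigma^\infty X_+\to\underline{f_\sharp\Sph}$ be the canonical map, and put $\zeta=g_*\xi(X/S)\in\Gamma(S,f_\sharp\Sph\otimes KO)$. The element ${\mathfrak p}(\zeta)$ is obtained by pulling $\zeta$ back to $X$ and collapsing to $\Sph^\Delta$. Since $\xi$ commutes with base change, ${\mathfrak p}(\zeta)=\gamma_\ell(X\times_SX/X,\Delta)$. So the integral in the statement is the image of $\zeta$ under the counit $f_\sharp\Sph\to\Sph$.

The functor $Rf_*\colon\cC_k(X_T/T)\to\cC_k(T/T)$ preserves the dualities, by means of the trace map. The cycle class of a section has trace $1$. So we have a commutative square of equivariant maps
$$\begin{array}{ccc}
\hat A(X/S)&\overset a\longrightarrow&\hat M(X/S)\\
\downarrow&&\downarrow\rlap{$\scriptstyle Rf_*$}\\
\hat A(S/S)&\overset a\longrightarrow&\hat M(S/S),
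\end{array}$$
where the left arrow is induced by $X_+\to S_+$. Hence the image of $\zeta$ is obtained from the self-dual system $(Rf_*\Lambda_k(m)[n])_k$ by inverting the lower arrow and mapping to $\Gamma(S,K(\Z_\ell))$. We have $\cC_k(T/T)=D_{\rm lis}(T,\Lambda_k)$, and $K(\Lambda_k)\to M_k(S)$ is already an equivalence \'etale locally. So this procedure is the one in Lemma \ref{lmsw}.1, and it gives $[Rf_*\Z_\ell(m)[n]]=[H^\bullet_\ell(X/S)]$.
\end{proof}

\begin{pr}\label{prdR}
There is a local class $\gamma_{dR}$ with values in $\cKO$ such that
$$[H^\bullet_{dR}(X/S)]=\int_f\gamma_{dR}(X\times_SX/X,\Delta)$$
for every proper smooth $f\colon X\to S$ of relative dimension $n$. The composite of $e_{dR}$ with $\cKO\to\cK$ factors through the unit $\Sph\to\cK$.
\end{pr}

\begin{proof}
For a shifted line bundle $\cL$, let $\cK^{\cL}$ denote $\cK$ with the action of $C_2$ given by ${\mathcal Hom}(-,\cL)$. Let $(p\colon U\to T,\sigma)$ be a pointed smooth scheme with normal bundle $N$, and put $\cL_\sigma=\det N^\vee[n]$. The fundamental local isomorphism of coherent duality gives a map $\sigma_*\cO_T\to p^*\cL_\sigma$. It lies in a discrete mapping space and commutes with base change. With this map, the functor $\sigma_*$ on perfect complexes preserves the dualities.

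For $f$ proper and smooth, we have $\cL_\Delta=\omega_{X/S}[n]$, and $p_2^*\cL_\Delta$ is the dualizing complex of $p_1$. By the residue property of the trace \cite{Co}, the composite
\begin{equation}\label{eqres}
\cO_X=Rp_{1*}\Delta_*\cO_X\to Rp_{1*}p_2^*\cL_\Delta\overset{\rm Tr}\longrightarrow\cO_X
\end{equation}
is a sign depending only on $n$. We normalize the local isomorphism so that it is $1$.

Direct image along $\sigma$ defines an equivariant map $\sigma_*\cK\to p^*\cK^{\cL_\sigma}$. By adjunction we get
$$\theta_\sigma\colon\Sph^\sigma\otimes\cK=p_\sharp\sigma_*\cK\longrightarrow\cK^{\cL_\sigma}.$$
We claim that it is an equivalence. The functor $p_\sharp\sigma_*$ is invertible, so the claim is that $\cK\to\sigma^!\cK$ is an equivalence. By \'etale excision we may assume that $U=\PP^n_T$ with a constant section. Then $U-\sigma$ is a line bundle over $\PP^{n-1}_T$. The claim follows from the $\A^1$-invariance of $\cK$ and the projective bundle formula.

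The exterior product makes $\cH_\sigma=\bigoplus_q\wedge^qN^\vee[n-q]$ self-dual with values in $\cL_\sigma$. We use the same sign convention for the shift as in $H^\bullet_{dR}$. We define
$$\gamma_{dR}(U/T,\sigma)=\theta_\sigma^{-1}[\cH_\sigma]
\in\Gamma(T,\Sph^\sigma\otimes\cK)^{hC_2}=\Gamma(T,\Sph^\sigma\otimes\cKO).$$

Let $f$ be proper and smooth. Consider the composite of equivariant maps
$$f_\sharp\cK\overset{\mathfrak p}\longrightarrow f_*(\Sph^\Delta\otimes\cK)
\overset{\theta_\Delta}\longrightarrow f_*\cK^{\cL_\Delta}\overset{Rf_*}\longrightarrow\cK.$$
By (\ref{eqpur}) and base change, its adjoint is the map $\cK=p_{1*}\Delta_*\cK\to p_{1*}p_2^*\cK^{\cL_\Delta}\to\cK$ induced by the functor $Rp_{1*}\Delta_*$. By (\ref{eqres}), this is the identity as a functor preserving dualities. So the composite is the counit, and
$$\int_f\gamma_{dR}(X\times_SX/X,\Delta)=[Rf_*\cH_\Delta].$$

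We pass from Hodge to de Rham cohomology by the homotopy used in \cite[\S2]{PP}. On $S\times\A^1$, with coordinate $s$, consider $Rf_*(\Omega^\bullet_{X/S}\otimes\Z[s],s\cdot d)[n]$. The trace kills the image of $d\colon R^nf_*\Omega^{n-1}\to R^nf_*\Omega^n$. So the exterior product and the trace define a symmetric form on this perfect complex. It is non-degenerate by the Hodge filtration and Serre duality. The fibers at $0$ and $1$ are $Rf_*\cH_\Delta$ and $H^\bullet_{dR}(X/S)$. They have the same class by Lemma \ref{lisse}.2.

Finally, let $U=N$ be a vector bundle, and let $z\colon\Sph\simeq p_\sharp\Sph\to\Sph^N$ be the collapse map. By the Koszul resolution, $\theta_\sigma(z\otimes1)$ is the class of $\sigma^*\sigma_*\cO=\bigoplus_q\wedge^qN^\vee[q]$, naturally in $N$. Since $n$ is even, this complex has the same class as $\cH_\sigma$ in $K_0(BGL_n)$. So the image of $e_{dR}$ in $\cK$ is the composite of $z\colon MT\to\Sph$ with the unit.
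\end{proof}

\section{Topological argument}\label{stop}

This section contains the proof of Theorem \ref{index}.2. Let $Y=MTU(n)^\wedge_2$ be the stalk of $MT$ at $\CC$. We write ${\mathsf c}_i$ for the Chern classes of ${\mathcal V}$, and $\alpha\in\pi_1\Sph$ for the Hopf element.

\begin{lm}\label{pi01}
There are towers of projective bundles $X_1,\ldots,X_r$ over $B$, of relative dimension $n$, with the following properties.

{\rm 1.} The map $([X_i])_i\colon\Sph^{\oplus r}\to MT$ is an isomorphism on $\pi_0$ and a surjection on $\pi_1$.

{\rm 2.} Let $X\to S$ be proper and smooth of relative dimension $n$, with $S$ connected. If the image of $[X]$ in $H^0(S,\pi_0MT)=\Z_2^r$ is $(a_i)$, then $\eta(X)=\sum a_i\eta(X_i)$.
\end{lm}

\begin{proof}
Let $C$ be the cofiber of the stabilization map $MTU(n)\to\Sigma^{-2n}MU$. We have $H_j(C)=H_{j+2n}(BU,BU(n))$. So $C$ is $1$-connected, and $\pi_2C=\Z$ is detected by ${\mathsf c}_{n+1}$. The homotopy of $MU$ is in even degrees. Hence $\pi_0Y=MU_{2n}\otimes\Z_2$, and $\pi_1Y$ is the cokernel of the Euler number $MU_{2n+2}\otimes\Z_2\to\Z_2$. The Euler number of $\PP^1\times\PP^n$ is $2(n+1)$, so $\pi_1Y$ has order at most $2$.

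A monomial of weight $n$ in the ${\mathsf c}_i$ defines a map $MT\to H\Z_2$. By (\ref{eqPT}), it takes $[X]$ to the corresponding Chern number of the fibers of $X$. Chern numbers detect $MU_{2n}\otimes\Z_2$. So, for $X$ over $B$, the stalk of $[X]$ at $\CC$ is the cobordism class of $X(\CC)$.

The ring $MU_*$ is generated by projective spaces and Milnor hypersurfaces \cite{St}. Their products are towers of projective bundles over $\Z$. Among those of dimension $n$, we choose a basis $X_1,\ldots,X_r$ of $MU_{2n}\otimes\Z_2$. This gives the assertion on $\pi_0$, which may be checked at one stalk.

By Theorem \ref{index}.1, $e_\ell$ takes $\alpha[\PP^n]\in\pi_1Y$ to $(n+1)\alpha\neq0$ in $\pi_1KO$. So $\alpha[\PP^n]$ generates $\pi_1Y$, and 1 follows.

In 2, each Chern number of $X$ is the combination, with coefficients $a_i$, of those of the $X_i$. By the Riemann-Roch theorem, $\eta$ is a universal rational combination of Chern numbers.
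\end{proof}

\begin{lm}\label{inj}
A map $Y\to KO$ is determined up to homotopy by the homomorphisms $\pi_{2j}Y\otimes\Q\to\pi_{2j}KU\otimes\Q$ induced by its complexification.
\end{lm}

\begin{proof}
The spectrum $MTU(n)$ is bounded below and of finite type, and it has only even cells. So the Chern character is injective on $KU^0(Y)$. By the cofiber sequence $\Sigma KO\overset\alpha\to KO\to KU$, it suffices to show that $KO^1(Y)=0$. This is clear for $n=0$, so we assume $n\ge2$.

We use the Atiyah-Hirzebruch spectral sequence, which converges because its terms are profinite. The terms contributing to $KO^1(Y)$ are $H^p(Y,\pi_{p-1}KO)=H^p(Y,\F_2)$ for $p\equiv2\bmod8$. The differential $d_2$ out of such a term is $Sq^2$. The one into it is $Sq^2$ composed with the surjective reduction modulo $2$. So it is enough to show that the homology of $H^*(Y,\F_2)$ for $D=Sq^2$ lies in degrees divisible by $8$.

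We have $H^*(Y,\F_2)=\tau\cdot\F_2[{\mathsf c}_1,\ldots,{\mathsf c}_n]$, where $\tau$ is the Thom class, of degree $-2n$. The operator $D$ is a derivation of square zero. It satisfies
$$D\tau={\mathsf c}_1\tau,\qquad D{\mathsf c}_1={\mathsf c}_1^2,\qquad D{\mathsf c}_n={\mathsf c}_1{\mathsf c}_n,$$
and $y_i=D{\mathsf c}_{2i}$ equals ${\mathsf c}_1{\mathsf c}_{2i}+{\mathsf c}_{2i+1}$ for $1\le i<m$. So the complex is the tensor product of the $\F_2[{\mathsf c}_{2i},y_i]$ and of $\tau\cdot\F_2[{\mathsf c}_1,{\mathsf c}_n]$.

The homology of $\F_2[{\mathsf c}_{2i},y_i]$ is $\F_2[{\mathsf c}_{2i}^2]$, and ${\mathsf c}_{2i}^2$ has degree $8i$. In the last factor,
$$D(\tau{\mathsf c}_1^a{\mathsf c}_n^b)=(1+a+b)\,\tau{\mathsf c}_1^{a+1}{\mathsf c}_n^b.$$
So its homology has the basis $\tau{\mathsf c}_n^b$ with $b$ odd. The degree $2n(b-1)$ of this class is divisible by $8$, since $n$ is even.
\end{proof}

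\begin{proof}[Proof of Theorem {\rm\ref{index}.2}]
We apply Lemma \ref{inj}. For $j=0$, both maps take $[X_i]$ to the Euler number of $X_i$, by Theorem \ref{index}.1. So they agree by Lemma \ref{pi01}.1.

Let $j\neq0$. The homomorphism induced by $e_{dR}$ factors through $\pi_{2j}\Sph\otimes\Q=0$, by Proposition \ref{prdR}. The one induced by $e_\ell$ is equivariant for ${\rm Gal}(\bar\Q/\Q)$, because $e_\ell$ is defined over $B$. The action on its target is trivial, since the sheaf $KU$ is constant. Its source $H_{2j}(Y,\Q_2)$ is dual to the space of polynomials of weight $n+j$ in the ${\mathsf c}_i$, multiplied by the Thom class of $-{\mathcal V}$. So the source is a sum of copies of $\Q_2(j)$, and this homomorphism vanishes too.
\end{proof}

\section{Descent}\label{sdesc}

We deduce Theorem \ref{main} from Theorem \ref{index}. Put $A=\tau_{\ge0}MT$. The maps $e_\ell$ and $e_{dR}$ induce maps
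$$\bar e_\ell\colon A\to\tau_{[0,2]}KO=P,\qquad
\bar e_{dR}\colon A\to\tau_{[0,2]}\cKO=P.$$
With the notation of Lemma \ref{pi01}, let $\epsilon$ be the composite
$$A\longrightarrow H\pi_0A=H\Z_2^r\longrightarrow H\F_2
\longrightarrow\Sigma^2H\F_2=\tau_{\ge2}P\longrightarrow P.$$
Here the second arrow is $(a_i)\mapsto\sum a_i\eta(X_i)$, and the third is the cup-product with $c_\ell-c_2\in H^2(B)$. For $X\to S$ proper and smooth of relative dimension $n$, we regard $[X]$ as an element of $A^0(S)=MT^0(S)$. By Lemma \ref{pi01}.2, $\epsilon[X]$ has rank $0$ and
\begin{equation}\label{eqeps}
w(\epsilon[X])=1+\eta(X)\cdot(c_\ell-c_2).
\end{equation}

\begin{pr}\label{prdesc}
The maps $\bar e_\ell$ and $\bar e_{dR}+\epsilon$ are homotopic in $\cD(B)$.
\end{pr}

\begin{proof}
Put $d=\bar e_\ell-\bar e_{dR}-\epsilon$. The classes $[X_i]$ define a cofiber sequence
$$\Sph^{\oplus r}\longrightarrow A\overset q\longrightarrow Q
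\overset\partial\longrightarrow\Sigma\Sph^{\oplus r}.$$
By Lemma \ref{pi01}.1, we have $\pi_iQ=0$ for $i<2$. So the group of homotopy classes of maps $Q\to P$ is ${\rm Hom}(\pi_2Q,\F_2)$. Since $B$ is connected, such a map vanishes if its stalk at $\CC$ does.

By Theorem \ref{index}.1, Lemma \ref{tower} and (\ref{eqeps}), the element $d[X_i]\in P^0(B)$ has rank $0$ and $w_1=w_2=0$. So it is zero, and $d=d'\circ q$ for some $d'\colon Q\to P$.

The stalk of $\epsilon$ at $\CC$ is zero. So the stalk of $d$ is zero, by Theorem \ref{index}.2. Hence the stalk of $d'$ is $g\circ\partial$ for a map of spectra $g\colon\Sigma\Sph^{\oplus r}\to P$. The source and the target of $g$ are constant over $B$, so $g$ extends to a map in $\cD(B)$. Then $d'-g\circ\partial$ has zero stalk, and so it is zero. Thus $d=g\circ\partial\circ q=0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
By noetherian approximation, $f$ descends to a scheme of finite type over $B$. So does a symmetric strict perfect complex representing $H^\bullet_{dR}(X/S)$. All the classes involved commute with pull-back.

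1. We may assume that $S$ is of finite type over $B$. By Theorem \ref{index}.1, Proposition \ref{prdesc} and (\ref{eqeps}), we have
$$w[H^\bullet_\ell(X/S)]=w[H^\bullet_{dR}(X/S)]\cdot(1+\eta\cdot(c_\ell-c_2))$$
in $1+H^1(S)+H^2(S)$. By Lemmas \ref{lmsw}.2 and \ref{lmhw}, its components of degrees $1$ and $2$ are the asserted formulas.

2. Let $k$ be the separably closed field. Embed in $\CC$ the strict henselization of $B$ at $\Spec k$. This identifies the stalks at $k$ and at $\CC$ of all lisse objects on $B$, functorially. By Theorem \ref{index}.2, we obtain an equivalence $\iota\colon\cKO\to KO$ over $k$ that preserves the units and satisfies $\iota\circ e_{dR}=e_\ell$. Pull back $[X]$ from a model of finite type over $B$. Theorem \ref{index}.1 gives
$$[H^\bullet_\ell(X/S)]=e_\ell[X]=\iota\,e_{dR}[X]=\iota[H^\bullet_{dR}(X/S)]$$
in $KO^0(S)$.

It remains to show that $w(\iota[C])=hw(C)$ in all degrees, for every symmetric strict perfect complex $C$ on a $k$-scheme of finite type. As in Lemma \ref{lmhw}, we reduce to a symmetric line bundle $L$, of class $x$. Since $2$ is a square in $k$, the form $\langle1\rangle\oplus L$ is the trace form of the double covering of class $x$. As $\iota$ preserves the units, $\iota[\langle1\rangle\oplus L]$ is the class of the permutation representation of this covering. Hence $w(\iota[L])=1+x=hw(L)$.
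\end{proof}

\end{document}
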